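\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\bs}{\backslash}
\newcommand{\g}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\sff}{\mathsf f}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GL}{GL}
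\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Fourier--Jacobi coefficients in arbitrary corank]{On the Ichino--Ikeda formula for Fourier--Jacobi coefficients on metaplectic and symplectic groups in arbitrary corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lapid and Mao expressed the Whittaker coefficient of a cusp form on the metaplectic group through a central $L$-value, under restrictions at the archimedean places. This coefficient is the case $m=0$ of the Fourier--Jacobi period for $\Mp_n\times\Sp_m$. We prove the corresponding formula for all $n$ and $m$, over any number field, for cuspidal representations with generic parameters, the one on $\Sp_m$ being tempered. This settles Xue's refinement of the Gan--Gross--Prasad conjecture in every corank, with either group as the larger one.
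\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field, $\A$ its ring of adeles and $\psi$ a non-trivial character of $F\bs\A$. Write $\Sp_n$ for the symplectic group of rank $n$ and $\Mp_n$ for its metaplectic double cover. Let $\pi$ be an irreducible genuine cuspidal representation of $\Mp_n(\A)$. Assume that its parameter relative to $\psi$ is \emph{generic}, that is, an isobaric sum $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ of distinct cuspidal representations of symplectic type. Put $\Delta_n^S=\prod_{i=1}^n\zeta_F^S(2i)$. When the $\psi$-Whittaker coefficient $\cW$ is non-zero on $\pi$, Lapid and Mao \cite{LM1} conjectured, by analogy with \cite{II}, that
\begin{equation}\label{eq:LM}
|\cW(\varphi)|^2=2^{-k}\Delta_n^S\frac{L^S(\frac12,\Pi)}{L^S(1,\Pi,\sym^2)}\int^*_{N(F_S)}\ip{u\varphi}{\varphi}\psi_N(u)^{-1}\,du .
\end{equation}
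Here $S$ is a large finite set of places, $N$ is a maximal unipotent subgroup and the integral is regularized. In \cite{LM2} they proved \eqref{eq:LM} up to a product of local constants. Their main theorem, combined with \cite{ILM} at the real places, is the following.

\begin{theorem}[\cite{LM3}]\label{thm:LM}
At each finite place the local constant is the root number of $\Pi_v$. Consequently \eqref{eq:LM} holds if $F$ is totally real and $\pi_\infty$ is square-integrable.
\end{theorem}

The Whittaker coefficient is the first in a series of periods. Let $m\ge0$ and let $\sigma$ be an irreducible cuspidal representation of $\Sp_m(\A)$ with generic parameter $\Sigma=\Sigma_1\boxplus\dots\boxplus\Sigma_l$, of degree $2m+1$. Put $r=\max(n,m)$ and $r_0=\min(n,m)$. Let $R\subset\Sp_r$ be the semidirect product of $\Sp_{r_0}$ with the unipotent radical of the parabolic subgroup with Levi part $\GL_1^{r-r_0}\times\Sp_{r_0}$. The Weil representation $\omega_\psi$, together with a non-degenerate character, defines a representation $\omega_R$ of the cover of $R(\A)$, realized by theta functions $\vartheta$. The Fourier--Jacobi period \cite{GGP} is the linear form
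\[
\cP(\varphi\otimes\bar\phi\otimes\bar\eta)=\int_{R(F)\bs R(\A)}\varphi(u)\overline{\phi(u)\vartheta(\eta)(u)}\,du
\]
on $\pi\otimes\bar\sigma\otimes\bar\omega_R$. The form on the smaller group is inflated to $R$. Our main result is

\begin{theorem}\label{thm:main}
Let $n,m\ge0$ be arbitrary and assume that $\sigma$ is tempered at every place. For $S$ sufficiently large and $x\in\pi\otimes\bar\sigma\otimes\bar\omega_R$ unramified outside $S$,
\begin{equation}\label{eq:main}
|\cP(x)|^2=2^{1-k-l}\,\frac{\Delta_r^S}{\Delta_{r_0}^S}\,
\frac{L^S(\frac12,\Pi\times\Sigma)}{L^S(1,\Pi,\sym^2)L^S(1,\Sigma,\wedge^2)}\int^*_{R(F_S)}\ip{ux}{x}\,du .
\end{equation}
\end{theorem}

Measures and the regularization are specified in \S\ref{sec:not}. Formula \eqref{eq:main} was conjectured by Xue \cite{Xue} for tempered $\pi$ and $\sigma$. We do not assume that $\pi$ is tempered, nor that either representation has a Whittaker model. For $m=0$ the theorem is \eqref{eq:LM}, with no condition on $F$ or on $\pi_\infty$.

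\begin{corollary}
The period $\cP$ is non-zero if and only if $L(\frac12,\Pi\times\Sigma)\ne0$ and the local form in \eqref{eq:main} is non-zero for all large $S$.
\end{corollary}

Xue proved his formula in some cases of rank at most two, and related it to the conjecture of \cite{II}. That $\cP\ne0$ implies $L(\frac12,\Pi\times\Sigma)\ne0$ is due to Ginzburg--Jiang--Rallis, Yamana and Haan \cite{GJR,Ya,Ha}. For unitary groups the analogous formulas are known \cite{BPC,BLX,Mo}.

The case $n=0$ of Theorem \ref{thm:main} is a recent result of Lapid--Mao--Morimoto \cite{LMM}. We use it, and do not reprove it. It enters only through the constant $2^{1-l}$ and is not needed for $m=0$. We also rely on the classification of the discrete spectrum in \cite{Ar,GI}, and hence on the prerequisites of \cite{Ar}. Theorem \ref{thm:LM} is not used. We do not treat non-tempered $\sigma$, for which the local integrals may diverge.

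The proof reduces \eqref{eq:main} to equal rank, at the price of allowing either $\pi$ or $\sigma$ to be a space of Eisenstein series. A reduction of this kind appears in \cite{BPC}. We then prove a Main Identity \eqref{eq:MI}, which writes the inner product of two functions $\varphi\bar\vartheta$ as a Fourier coefficient of an Eisenstein series, or of its derivative. It comes from a Siegel--Weil formula for a kernel function. Kernels of this type were introduced by Ikeda and Ginzburg \cite{Ik,Gi}; see also \cite{Ji}, the see-saw identities of \cite{At} and the Siegel--Weil type formulas of \cite{GS}. Fourier coefficients are handled by root exchange \cite{GRS2}, organized as in \cite{GGS}. The local factors are identified by comparing two Plancherel formulas, an idea from \cite{Sa,GW,BP1}. This uses a globalization in the manner of \cite{BS} and \cite[Appendix A]{ILM}.

The reduction and the Main Identity are in \S\ref{sec:red}, followed by a sketch in \S\ref{sec:sketch}. The identity is proved in \S\S\ref{sec:root}--\ref{sec:MI} and the theorem in \S\ref{sec:spec}. The appendix computes some Jacquet modules.

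\section{Notation and preliminaries}\label{sec:not}

\subsection{Groups and measures}
Write $[X]=X(F)\bs X(\A)$. Adelic groups carry Tamagawa measures. Local groups carry the measures defined by Chevalley bases and the self-dual measure on $F_v$. The set $S$ contains the archimedean and dyadic places. It is so large that $\psi$, the given representations and the finitely many rational structures below are unramified outside it. Thus $\prod_{v\notin S}\Sp_r(\mathcal O_v)$ has volume $1/\Delta_r^S$. Rational points and unipotent subgroups are lifted to the cover.

Representations are smooth and of moderate growth, and tensor products are completed unless we say otherwise. An \emph{automorphic function} is a smooth function of uniform moderate growth on the automorphic quotient. For Eisenstein series see \cite{MW}, and \cite{La} for smooth sections. We put $\nu=|\cdot|$. In estimates, $M$ is an arbitrarily large exponent.

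\subsection{Characters}
We identify a symplectic Lie algebra $\g$ with its dual by $\frac12\tr$. We write $\g^f$ for a centralizer and $\g(h\ge2)$, etc., for sums of eigenspaces of $h$. If $N=\exp\fn$ is unipotent and $X\perp[\fn,\fn]$, put $\psi_X(\exp y)=\psi(\frac12\tr Xy)$ and
\[
\cF_{N,X}(\Phi)=\int_{[N]}\Phi(u)\psi_X(u)^{-1}\,du .
\]
The local coinvariants of a representation $\cE$ are denoted $\cE_{N,X}$. We omit $X$ when it is clear.

\subsection{Weil representation}
Let $\omega=\omega_\psi$ be the Weil representation attached to a symplectic space $V$. For $X\subset V$ isotropic, the cover of $\GL(X)$ acts at the origin of the mixed model by $\gamma_\psi|\det|^{1/2}$. We use $\gamma_\psi$ to identify its genuine representations with those of $\GL(X)$. The map $\eta\otimes\bar\eta'\mapsto\ip{\omega(\cdot)\eta}{\eta'}$ identifies $\omega\otimes\bar\omega$ with $\cS(V(\A))$, and
\begin{equation}\label{eq:theta}
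\vartheta(\eta)(g)\overline{\vartheta(\eta')(g)}=\sum_{v\in V(F)}\ip{\omega(g^{-1}v)\eta}{\eta'} .
\end{equation}
In equal rank $\dim\Hom(\pi_v\otimes\bar\omega_v,\sigma_v)\le1$ for irreducible $\pi_v$, $\sigma_v$ \cite{Sun,LS}.

\subsection{Parameters}\label{ss:par}
We use the following facts from \cite{Ar,GI,GRS2,MS}. Every discrete representation of $\Sp_r(\A)$ or $\Mp_r(\A)$ has an elliptic $A$-parameter. If it is not generic, then almost all local components have no Whittaker model. If it is generic, then the local components are constituents of representations $\Ind(\delta\otimes\lambda)$. Here $\delta$ is square-integrable and the coordinates of $\Re\lambda$ are bounded in absolute value by a constant $<\frac12$ depending only on $r$. The unramified components are irreducible principal series.

For $\Sp_m$, the discrete spectrum with a generic parameter $\Sigma$ is cuspidal and multiplicity free, with local components in the packets of $\Sigma_v$. For a given Whittaker datum it has exactly one generic member $\sigma'$. If $\sigma'$ is tempered, then by \cite[Theorem 1.1]{LMM}
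\begin{equation}\label{eq:LMM}
\cW(\phi)\overline{\cW(\phi')}=\frac{2^{1-l}\Delta_m^S}{L^S(1,\Sigma,\wedge^2)}\,\mathrm I(\phi,\phi'),\qquad\phi,\phi'\in\sigma'.
\end{equation}
Here $\mathrm I$ is the regularized Whittaker integral of the matrix coefficient over $N(F_S)$. It is compatible with parabolic induction through Jacquet integrals \cite[\S2]{LM1}.

The Plancherel density of $\Sp_m(F_S)$ is constant on tempered packets, by Harish-Chandra and \cite{BP2}. It therefore defines a measure $\mu$ on tempered parameters $\Lambda$. The Whittaker--Plancherel formula \cite{Wa,SV,BP1} states that a Harish-Chandra--Schwartz Whittaker function $\sA$ satisfies
\begin{equation}\label{eq:WP}
\sA=\int\sA_\Lambda\,d\mu(\Lambda),\qquad\sA_\Lambda=\sum_x\ip{\sA}{W_x}W_x .
\end{equation}
Here $x$ runs over an orthonormal basis of the generic member of $\Lambda$, and $|W_x(e)|^2=\mathrm I(x,x)$.

\subsection{The regularized integral}\label{ss:reg}
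We work over $F_S$. Let $\chi_i$ be smooth compactly supported functions on $\Sp_r$, eventually equal to $1$ on any compact set, of fixed level and with uniformly bounded two-sided derivatives. Define
\[
\alpha(x,x')=\int_R^*\ip{ux}{x'}\,du=\lim_i\int_R\chi_i(u)\ip{ux}{x'}\,du .
\]
On the positive chamber the matrix coefficients of $\omega$ are $O(\prod|a_i|^{-1/2})$. So those of $\pi\otimes\bar\omega$ are Harish-Chandra--Schwartz, with a power saving, and the integral converges absolutely when $r=r_0$.

Let $j=r-r_0>0$. Let $\rho_1$ be the one of $\pi,\bar\sigma$ on the larger group and $\rho_0$ the other. Take $\tau$ tempered on $\GL_j$, in its Whittaker model with the Kirillov inner product. Evaluating Whittaker functions at $1$, and the mixed model of $\omega$ at the last basis vector, gives an isometry
\[
(\tau\rtimes\rho_0)\otimes\bar\omega\longrightarrow\Ind_R^{\Sp_r}(\rho_0\otimes\bar\omega_R),\qquad y\mapsto\mathbf F_y .
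\]
Its image contains the compactly supported sections, by the theory of the Kirillov model \cite{BZ,Ja,Ke}.

Regard a matrix coefficient of $\rho_0\otimes\bar\omega_R$ as a measure supported on $R$. Its two-sided smoothings are matrix coefficients of $(\tau\rtimes\rho_0)\otimes\bar\omega$, so they are integrable against those of $\rho_1$, with a power saving. Write the Dirac measure as a sum of derivatives of compactly supported functions of high finite smoothness. It follows that our measure extends continuously to functions whose derivatives grow slightly faster than the matrix coefficients of $\rho_1$. Hence the limit exists. For compactly supported $\mathbf F_y$ we also get
\begin{equation}\label{eq:locred}
\alpha(x_1\otimes y,x_1\otimes y)=\iint_{(R\bs\Sp_r)^2}\alpha\big(gx_1\otimes\mathbf F_y(g),g'x_1\otimes\mathbf F_y(g')\big)\,dg\,dg',
\end{equation}
where the left side is the equal rank integral. Indeed, this is Fubini's theorem when the coefficient of $\rho_1$ is replaced by a compactly supported function.

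The stable integral and the regularization by Fourier transform \cite{LM1,SV,Xue} are also continuous extensions of the ordinary integral, so they agree with $\alpha$. For $m=0$ and non-tempered $\pi$, agreement with \cite{LM1} follows by analytic continuation in $\lambda$.

\subsection{Cuspidal components}
Let $\phi$ be a $K$-finite automorphic form on a Levi subgroup of a metaplectic group. Suppose that its cuspidal support is the class of one unitary datum $\rho$, with stabilizer $W(\rho)$ in the Weyl group. Its cuspidal components are polynomials $\phi_{w\rho}$ on the real Lie algebra of the split centre of the inducing Levi subgroup, with values in $\Ind w\rho$. They determine $\phi$. Let $p_{w\rho}$ be their homogeneous parts in the largest degree that occurs among them.

\begin{lemma}\label{lem:MS}
\begin{enumerate}
\item We have $p_{w\rho}(wH)=M(w,0)p_\rho(H)$. If the degree is zero, then $\phi=|W(\rho)|^{-1}E(\phi_\rho,0)$.
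\item On a product of general linear groups, a non-zero $\phi$ has a non-zero Whittaker function.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $w$ is an elementary symmetry. Take the constant term to the Levi subgroup it generates, and then the coefficient of a monomial in the central variables. This reduces us to relative rank one. The regularized inner product of $\phi$ and $E(f,\bar\lambda)$ is invariant. It vanishes for generic $\lambda$, because the Hecke eigenvalues differ. So their truncated inner product is
\[
\int^T\ip{\phi_\rho(t)}{f}e^{\lambda t}dt+\int^T\ip{\phi_{w\rho}(t)}{M(w,\bar\lambda)f}e^{-\lambda t}dt ,
\]
where $\int^T$ is the primitive without constant term. This is holomorphic at $\lambda=0$. The cancellation of the highest pole and the unitarity of $M(w,0)$ give the relation. The last assertion follows by comparing cuspidal components.

(2) If there is a counterexample, there is one which is a Hecke eigenform. Write $\rho=\otimes\rho_i$. Then $\phi_\rho$ is killed by the operators $\sum_i\tr(\rho_{i,v}^a)(q_v^{-a\partial_i}-1)$, for almost all $v$ and all $a\ge1$. The poles at $s=1$ of the logarithmic derivatives of $L^S(s,\rho_i\times\rho_{i'}^\vee)$ separate inequivalent $\rho_i$ and different powers of $a\log q_v$. Hence $\phi_\rho$ is killed by the power sums of the $\partial_i$ over each isomorphism class, so it is $W(\rho)$-harmonic.

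Now $M(w,0)=-1$ for a transposition $w\in W(\rho)$ \cite{KS}. By (1) the top part of any form with this support is skew. Thus $p_\rho$ is a multiple of the Vandermonde polynomial $\mathsf V$ of $W(\rho)$, and $\phi$ is the value at $0$ of some $E(f,\lambda)/\mathsf V(\lambda)$. The Whittaker function of the latter is a Jacquet integral divided by $\mathsf V(\lambda)\prod_{i<i'}L^S(1+\lambda_i-\lambda_{i'},\rho_i\times\rho_{i'}^\vee)$. It is non-zero at $0$.
\end{proof}

\section{A reduction of the main theorem}\label{sec:red}

\subsection{Equal rank}
Let $\tau$ be an everywhere tempered unitary cuspidal representation of $\GL_j(\A)$, such that the square of its central character $\omega_\tau$ is non-trivial on the ideles of norm one. Automorphic induction provides one. We may twist $\tau$ by $\nu^s$, $s\in i\R$, and we take $s$ outside a suitable countable set.

For $\pi_0$ cuspidal with generic parameter $\Pi_0$, let $\tau\rtimes\pi_0$ be the irreducible representation realized on Eisenstein series. Its inner product is the integral of sections over the quotient of the adelic group by the rational parabolic subgroup, its adelic unipotent radical and $\R_{>0}$. The last group has the measure $d\log|\det|$. The parameter of $\tau\rtimes\pi_0$ is $\Pi=\Pi_0\boxplus\tau\boxplus\tau^\vee$, and $k$ denotes the number of summands of $\Pi_0$. Define $\tau\rtimes\sigma_0$, $\Sigma$ and $l$ similarly. A star on an $L$-function denotes its leading Laurent coefficient.

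By Rankin--Selberg theory (cf.\ \cite[\S4]{LM1}), this inner product is
\begin{equation}\label{eq:ratio}
(\Delta_{r_0}^S/\Delta_r^S)\,L^{S*}(1,\tau\times\tau^\vee)
\end{equation}
times that of \S\ref{ss:reg}. Together with Shahidi's formula for the Whittaker coefficient of an Eisenstein series, this shows that \eqref{eq:LMM} holds for $\tau\rtimes\sigma_0'$ as well, with $L^{S*}$ in place of $L^S$.

\begin{theorem}\label{thm:eq}
Let $\pi$ and $\sigma$ be representations of $\Mp_n(\A)$ and $\Sp_n(\A)$, $n\ge1$, with $\sigma$ tempered. Assume that one is cuspidal with generic parameter and that the other is either of this kind or an Eisenstein representation as above. Then, for $S$ large,
\[
|\cP(x)|^2=2^{1-k-l}\frac{L^S(\frac12,\Pi\times\Sigma)}{L^{S*}(1,\Pi,\sym^2)L^{S*}(1,\Sigma,\wedge^2)}\,\alpha(x,x).
\]
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{thm:main}]
Use the notation of \S\ref{ss:reg}, and let $\Lambda_i$ be the parameter of $\rho_i$. The unfolding and the unramified computation of \cite{GJRS,Sh} give, for $\mathbf F_y$ compactly supported at $S$,
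\[
|\cP(x_1\otimes y)|=\frac{\Delta_{r_0}^S}{\Delta_r^S}
\left|\frac{L^S(\frac12,\tau\times\Lambda_1)}{L^S(1,\tau\times\Lambda_0)L^S(1,\tau,\varrho)}
\int_{R(F_S)\bs\Sp_r(F_S)}\cP(gx_1\otimes\mathbf F_y(g))\,dg\right| .
\]
Here $\varrho=\sym^2$ if $\rho_0=\pi$ and $\varrho=\wedge^2$ otherwise. The numerator is non-zero for our generic twist. Substitute this, \eqref{eq:locred} and \eqref{eq:ratio} in Theorem \ref{thm:eq}. All factors involving $\tau$ cancel. Letting $\mathbf F_y$ tend to a Dirac section gives \eqref{eq:main}.
\end{proof}

From now on $\pi$ is as in Theorem \ref{thm:eq}. Put $d=2n$ and $G=\Sp(V)$, where $\dim V=d$. Put $\Omega=\pi\otimes\bar\omega$, and let $\iota(\varphi\otimes\bar\eta)=\varphi\overline{\vartheta(\eta)}$, a function on $[G]$.

\subsection{A Rankin--Selberg integral}
Let $L_+$ be a symplectic space of dimension $d$ with a principal $\mathfrak{sl}_2$-triple $(e_+,h_+,f_+)$. Let $L_-$, with $(e_-,h_-,f_-)$, be a copy with the opposite form. Put
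\[
V'=L_+\oplus L_-,\quad G'=\Sp(V'),\quad H=\Sp(L_-),\quad h'=h_++h_-,\quad f'=f_++f_- .
\]
Let $Z_L$ act by $1$ on the diagonal Lagrangian $L\subset V'$ and by $-1$ on the antidiagonal. The element $f'$ defines characters of the groups with Lie algebras
\begin{gather*}
\fn_H=\mathfrak h(h_->0),\qquad\fn^\sharp=\g'(h_+\ge2)+\g'(h_+=1,\,h_->0)+\fn_H,\\
\fn'=\g'(h'\ge2),\qquad\fn_L=\g'(Z_L>0)+\g'(Z_L=0,\,h'>0).
\end{gather*}
We now write $\cW=\cF_{N_H}$ and $W_\phi(h)=\cW(h\phi)$.

The group $J=\exp\g'(h_+\ge1)$ has the Heisenberg group of $L_-$ as a quotient. We choose $f_+$ so that the corresponding Weil representation is $\omega_\psi$. For a genuine automorphic function $\sF$ on the cover of $G'$ put
\[
\cD(\sF,\eta)(h)=\int_{[J]}\sF(uh)\overline{\vartheta(\eta)(uh)}\,du,\qquad h\in H(\A).
\]
Unfolding $\vartheta$ gives $\cW(\cD(\sF,\eta))=\cF_{N^\sharp}(\eta*\sF)$, where $\eta*$ is integration against $\bar\eta$ over $\g'(h_+=1,h_-<0)$.

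Let $\sff\in\Ind\Pi$ be a section for the stabilizer of $L$. Let $E(\sff,u)$ be its Eisenstein series and $W_\sff$ its $(N_L,\psi_{f'})$-equivariant Whittaker function. Put
\[
A(\sff,\eta,h)=\int_{(N^\sharp\cap N_L)(\A)\bs N^\sharp(\A)}W_{h\eta*h\sff}(x)\psi_{f'}(x)^{-1}\,dx .
\]
Up to rational conjugation this is the transform of \cite{GRS1}; cf.\ \cite[\S6.1]{LM3}. The estimates of \cite[\S4]{LM2} are unaffected by the cover. They show that the integral converges absolutely and that, on the torus of $H(F_S)$,
\[
A(\sff_u,\eta,a)\ll\delta^{1/2}(a)|\det a|^{\Re u+\epsilon}\prod_{\beta\ \mathrm{simple}}(1+|\beta(a)|)^{-M}
\]
for some $\epsilon>0$. Here $\delta$ is the modulus of the Borel subgroup, and we use that the exponents of $\Pi_S$ are less than $\frac12$. In particular $A(\sff,\eta,\cdot)$ is Harish-Chandra--Schwartz on $H(F_S)$. Set
\[
E^*(\sff)=2^{-k}E(\sff,0)\ \text{ if $\pi$ is cuspidal},\qquad
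E^*(\sff)=2^{-k-1}\partial_uE(\sff,0)\ \text{ otherwise}.
\]

\begin{lemma}\label{lem:RS}
Let $\phi$ be a cusp form on $H$ with tempered generic parameter $\Sigma$, and let all data be unramified outside $S$. Then
\[
\ip{\cD(E^*(\sff),\eta)}{\phi}=\frac{2^{-k}L^S(\frac12,\Pi\times\Sigma)}{\Delta_n^SL^{S*}(1,\Pi,\sym^2)}\int_{N_H(F_S)\bs H(F_S)}A(\sff,\eta,h)\overline{W_\phi(h)}\,dh .
\]
If $\pi$ is cuspidal and $\phi=\int_{i\R}\phi_s\,ds$ is a pseudo-Eisenstein series with $\phi_s\in\tau\nu^s\rtimes\sigma_0$, the same holds with the right side integrated over $s$.
\end{lemma}

\begin{proof}
By \cite{GRS1,GRS2}, for $\Re u\gg0$ the pairing with $\cD(E(\sff,u),\eta)$ unfolds to the adelic integral of $A\overline{W_\phi}$. Its part outside $S$ is $L^S(u+\frac12,\Pi\times\Sigma)/\Delta_n^SL^S(2u+1,\Pi,\sym^2)$. Continuing to $u=0$ gives the first assertion.

In the unfolding, the non-open orbits of $J\rtimes H$ on Lagrangians vanish because of the character of $J$. Cuspidality is used only for the degenerate terms in the mirabolic Fourier expansion of $\Pi$. These pair a constant term of $\phi$ with a constant term of $\Pi$ on a general linear group. They vanish in the second case too, since no twist of $\tau$ is self-dual.

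We can continue to $u=0$ under the integral over $s$. Indeed, the section is Paley--Wiener in $s$ and the $L$-function is entire and polynomially bounded. The Whittaker coefficients of Eisenstein series are polynomially bounded in mean square, by the spectral theorem and Sobolev's lemma.
\end{proof}

\subsection{The Main Identity}
We identify the spherical Hecke algebras of $G$ and $H$. Fix a place $w\notin S$. Let $z$ be the Hecke operator at $w$ whose Satake transform is a sufficiently high power of
\[
c\mapsto\det(1-q_w^{-1/2}\,\Pi_w\otimes c).
\]
It is self-adjoint and does not vanish at tempered $c$.

\begin{proposition}\label{prop:MI}
There are a representation $\cK=\cK_S\otimes\bigotimes_{v\notin S}\cK_v$ of $H(\A)$, with spherical vectors $\Psi_v^0$, and a map $q=q_S\otimes\bigotimes q_v:\cK\to\Omega$ with the following properties.
\begin{enumerate}
\item The map $q_S$ has dense image and each $q_v$ is onto. For every spherical Hecke operator $t$ we have $q_v(t\Psi_v^0)=t\xi_v^0$, where $\xi_v^0$ is the product of the spherical vectors.
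\item Let $\Psi\in\cK$ and let $\xi$ lie in the algebraic tensor product of $\pi$ and $\bar\omega$, both unramified at $w$. There is a finite sum of pairs $(\sff,\eta)$, unramified at all $v\notin S$ where $\Psi$ and $\xi$ are, such that
\begin{equation}\label{eq:diag}
A(\sff,\eta,h)=\ip{q(h\Psi)}{\xi},\qquad h\in H(\A).
\end{equation}
Moreover $\sD=z^2\cD(E^*(\sff),\eta)$ satisfies, whenever $h_w=1$,
\begin{equation}\tag{MI}\label{eq:MI}
\cW(h\sD)=\ip{\iota(z\,q(h\Psi))}{\iota(z\xi)}_{L^2([G])} .
\end{equation}
\item The functions $\sD$ and $\iota(z\xi)$ are rapidly decreasing, with all their derivatives. The latter holds for any $\xi\in\Omega$ unramified at $w$.
\end{enumerate}
\end{proposition}

\section{An informal sketch}\label{sec:sketch}

Nothing in this section is used later. We construct a representation with parameter $\Pi\boxtimes S_{d+1}$. All its Fourier coefficients are attached to nilpotent elements with $X^d=0$. Its coefficient of type $[(d-1)^d,1^{2d}]$ is a kernel $\theta$ on the cover of $G\times G'$, which adds $\Pi$ to parameters. So it takes $\pi$ to forms with parameter $\Pi\boxplus\Pi$, and these must come from Eisenstein series. The factor $2^{-k}$ is the inverse of the order of a stabilizer in the Weyl group.

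On the other hand, the $N^\sharp$-coefficient of $\theta$ has the shape $\vartheta\bar\vartheta\varphi$ with $\varphi\in\pi$. This gives \eqref{eq:MI}, and the term $v=0$ of \eqref{eq:theta} gives \eqref{eq:diag}. Now expand both identities spectrally. The first matches $|\cP|^2$ with an $L$-value times a local zeta integral. The second matches that zeta integral with $\alpha$.

\section{Root exchange}\label{sec:root}

\subsection{Depth}
Let $U$ be the split quadratic space of dimension $d-1$ with anisotropic kernel $\langle1\rangle$. Let $(e_U,h_U,f_U)$ be a principal triple in $\mathfrak{so}(U)$. For any symplectic spaces $V$, $V'$ it acts on $\VV=V\otimes U\oplus V'$. Put $\g=\mathfrak{sp}(\VV)$ and $\fn_U=\g(h_U\ge2)$. At a finite place let $\theta_{V,V'}(\cE)=\cE_{N_U,f_U}$. If instead $\VV=L_+\oplus\VV_0$, let $\cD\cE$ be the Fourier--Jacobi module for $f_+$, a representation of $\Sp(\VV_0)$ when $\cE$ is genuine.

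We say that $\cE$ has \emph{depth at most $d$} if, for every unipotent $N$, the relation $\cE_{N,X}\ne0$ implies that $X+\fn^\perp$ contains an element whose $d$-th power is zero.

\begin{lemma}\label{lem:depth}
A representation induced from a character of a parabolic subgroup with Levi part $\GL_{r_1}\times\dots\times\GL_{r_n}$ has depth at most $d$. This property passes to subquotients, to Jacquet modules, to $\theta_{V,0}(\cE)$ and to $\cD\cE$.
\end{lemma}

\begin{proof}
By Bruhat theory \cite[\S6]{BZ}, non-vanishing forces $X\perp\fn\cap\mathfrak p$ for a conjugate $\mathfrak p$ of the parabolic subalgebra. So $X+\fn^\perp$ meets the nilradical of $\mathfrak p$, which shifts a flag of length $d$. The assertions on subquotients and Jacquet modules are immediate.

For $\theta_{V,0}$, let $X\in f_U+\g(h_U\ge0)$ satisfy $X^d=0$, and let $Y=\tr_UX\in\mathfrak{sp}(V)$. With $T$ acting by $X$ we have $\VV=V[T]/B(T)V[T]$, where $B(T)=T^{d-1}-YT^{d-2}+\cdots$. Hence $T^d=B(T)(T+Y)$, and so $Y^d=0$.

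For $\cD$, use an $N$-stable Lagrangian in the Heisenberg group. Conjugating by it, we may assume that $X\in f_++\g(h_+\ge0)$. The quotient of $\VV$ by the $X$-span of the top vector of $L_+$ is $\VV_0$, and $X$ acts there by its component in $\mathfrak{sp}(\VV_0)$.
\end{proof}

\subsection{Deformation}\label{ss:def}
Let $(e,h,f)$ be a triple in $\g$. Let $Z$ be a semisimple element with rational eigenvalues which commutes with it. Let $\fr'$ be a $Z$-stable subalgebra of the centralizer of the triple on which $Z$ is positive. We consider two situations.
\begin{enumerate}
\item[(a)] $X=f$ and $0<t<\infty$.
\item[(b)] $X=f+\sum_{i\ge1}X_i$, where $X_i$ has weights $(2i-2,-2i)$ under $(h,Z)$; moreover $Z\ge2$ on $\fr'$, and $0<t<1$.
\end{enumerate}
Put $h_t=h+tZ$ and $\fr_t=\g(h_t>1)+\fr'$. The $h_t$-weights of $X-f$ are $>-2$ and those of $[X,\fr']$ are $\ge0$. Thus $\psi_X$ is a character of $R_t$.

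The group changes at finitely many $t$. There it loses $\fw^-$ and gains $\fw^+$, where $\fw^\pm=\g(h_t=1,\pm Z>0)$. The form $\tr f[\cdot,\cdot]$ puts $\fw^-$ in duality with $\fw^+/\fc$, where $\fc=\fw^+\cap\g^f$. Root exchange \cite[\S7.1]{GRS2}, \cite{GGS}, followed by Fourier expansion along $\fc$, gives
\begin{equation}\label{eq:cross}
\cF_{R_{t-},X}=\sum_xI\cF_{R_{t+},X+x},\qquad I\ell(\Phi)=\int_{\fw^-(\A)}\ell(\exp(y)\Phi)\,dy .
\end{equation}
Here $x$ runs over the elements of $\g^e(h_t=-1)$ orthogonal to $\fr'$.

We recall the standard properties of $I$. It is injective and is a product of local transforms. It commutes, up to a modulus, with anything that normalizes both groups and their characters. For each $\Phi$ there is a $\Phi'$ with $I\ell(\Phi)=\ell(\Phi')$ for all $\ell$, and conversely. Spherical components outside $S$ may be left unchanged. At a finite place the coinvariants for $R_{t-}$ form a sheaf over the set of $x$, whose fibres are the coinvariants for $(R_{t+},X+x)$.

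\begin{lemma}\label{lem:rigid}
Assume that the depth is at most $d$ at some finite place and that $X^d=0$. Decompose $x$ according to the Jordan blocks of $f$. The term $x$ in \eqref{eq:cross} vanishes if $x$ has a non-zero component involving a block of size $d$. It also vanishes if $x$ has a non-zero component of positive $h$-weight between blocks of size $d-1$.
\end{lemma}

\begin{proof}
Suppose that $X'\in X+x+\fr_{t+}^\perp$ and $X'^d=0$. The part of $X'^d-X^d$ of $h_t$-weight $1-2d$ and negative $Z$-weight is $\sum_if^ixf^{d-1-i}$, so this sum vanishes. Thus each component of $x$ defines an extension of $F[T]/T^d$-modules. A block of size $d$ is projective and injective, so a component involving it lies in $[f,\g]\cap\g^e=0$.

Between blocks of size $d-1$, a component of positive weight is a multiple of $e^a$ with $1\le a\le d-2$. In the standard basis all terms of $\sum_if^ie^af^{d-1-i}$ have non-negative entries, and $fe^af^{d-2}\ne0$.
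\end{proof}

\subsection{Composition}
We also apply $I$ to left equivariant functions of uniform moderate growth. Call a composite of such transforms, from $N_2$ to $N_1$, \emph{canonical} if on functions compactly supported modulo $N_2$ it is integration against the character over $N_1\cap N_2\bs N_1$. This integral has compact support, since orbits of unipotent groups in quasi-affine varieties are closed.

There is at most one canonical composite, which we denote $I_{N_1,N_2}$. Indeed, each transform commutes with the limit over smooth cut-offs, by dominated convergence. For the same reason $I_{N_1,N_2}$ is given by the integral whenever that converges absolutely.

\begin{lemma}\label{lem:comp}
If $\fn_1\cap\fn_3\subset\fn_2=(\fn_2\cap\fn_1)+(\fn_2\cap\fn_3)$, then $I_{N_1,N_2}I_{N_2,N_3}$ is canonical.
\end{lemma}

\begin{proof}
The hypothesis identifies $N_2\cap N_3\bs N_2$ with $N_1\cap N_3\bs N_1\cap N_2$. Apply Fubini's theorem.
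\end{proof}

In particular the composite along one deformation is canonical, since each weight space enters or leaves at most once.

\subsection{Decay}\label{ss:decay}
In situation (a), the \emph{main term} is the one with $x=0$ at every step. Let $a$ lie in a split torus centralizing the triple and $Z$ and normalizing $\fr'$. Suppose that $a$ expands $\g^f(Z>0)$ by a factor at least $y$. Then the other terms, evaluated at $a\Phi$, add up to $O(y^{-M}\|a\|^C)$ with $C$ independent of $M$. To see this, move $a$ past $I$, replace $\Phi$ by $\Phi'$ and integrate by parts along $\fc$.

Let $\Sp(W)$ be a factor of the centralizer of the triple. The coefficient along $\g(h\ge1)$, paired with a theta function if $\g(h=1)\ne0$, is an automorphic function on $\Sp(W)$ or its cover. Its constant term along a maximal parabolic subgroup is of the form considered in (a), with $\fr'$ the nilradical.

\begin{lemma}\label{lem:decay}
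If the main terms of all these constant terms vanish, the function is rapidly decreasing.
\end{lemma}

\begin{proof}
For $a$ in a Siegel set some simple root is $\gg\|a\|^\epsilon$. There the function differs from the corresponding constant term by $O(\|a\|^{-M})$ \cite[I.2.10]{MW}. The preceding estimate applies to that constant term.
\end{proof}

\section{An auxiliary representation}\label{sec:aux}

Return to $\dim V=d$ and $V'=L_+\oplus L_-$. Put $\WW=\VV\otimes U$. Its dimension is $d(2b+1)$, where $2b+1=d^2-1$. For $v\notin S$ write $\Pi_v=\{\chi_1^{\pm1},\dots,\chi_n^{\pm1}\}$.

\begin{lemma}\label{lem:res}
There is an automorphic representation $\cR$ of $\Mp(\WW)$ with the following properties. For $v\notin S$, $\cR_v$ is the spherical subquotient of the representation induced from the character $\otimes_i\chi_i\circ\det$ of $\GL_{2b+1}^n$. The constant term to $\GL_d^b\times G$, followed by the Whittaker coefficient on $\GL_d^b$, is a non-zero map $\cR\to\pi$. The centre of $\GL_d^b$ acts on it by a character. The corresponding coinvariants of $\cR_v$ are isomorphic to $\pi_v$.
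\end{lemma}

\begin{proof}
Let $\pi$ be cuspidal. Consider the Eisenstein series induced from $\pi$ and the $\Pi_i\nu^{\lambda_{i,a}}$, $a=b,\dots,1$, near the point $\lambda^0_{i,a}=a$. The rank one intertwining operators are holomorphic there, except for simple poles along $\lambda_{i,a+1}-\lambda_{i,a}=1$ and $\lambda_{i,1}=1$. Indeed, a positive root takes the value $0$ or a value $\ge1$. In the second case the local operators converge, by \S\ref{ss:par}, and the poles are those of Rankin--Selberg $L$-functions.

Multiply by these $kb$ linear factors and evaluate at $\lambda^0$. The surviving constant terms come from Weyl elements that make all the polar roots negative. These roots form a basis, in which $\lambda^0$ has positive coordinates. So the residue is square-integrable \cite[I.4.11]{MW}. The term with exponent $-\lambda^0$ is a non-zero constant times a convergent product of local operators at $S$, hence is non-zero. Let $\cR$ be an irreducible summand on which it is non-zero.

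If $\pi=\tau\rtimes\pi_0$, let $\cR_0$ be this residue for $\pi_0$. Let $\cR$ be the space of Eisenstein series induced from $\cR_0$ and the Speh representation of length $2b+1$ attached to $\tau$. For a generic twist of $\tau$ the additional intertwining operators in its constant terms are holomorphic and invertible. So the component with blocks $\Pi\nu^{-b},\dots,\Pi\nu^{-1}$ is again non-zero, and there are no logarithms.

In both cases the geometric lemma shows that the coinvariants of the local induced representation form the principal series $\pi_v$, and that only these blocks contribute. The map is non-zero by Lemma \ref{lem:MS}(2). Its values have the cuspidal support of $\pi$ and no logarithms, so they lie in $\pi$ by Lemma \ref{lem:MS}(1).
\end{proof}

The $f_U$-coefficient for $\WW=\VV\otimes U$ turns each $\Phi\in\cR$ into an automorphic function on $\Mp(\VV)$. From now on $\cF$ refers to these functions. The construction factors through $\cE_v=\theta_{\VV,0}(\cR_v)$, which has depth at most $d$ for $v\notin S$. In $\g$ put
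\[
h=h_U+h',\qquad f=f_U+f',\qquad h_\infty=h+t_0Z_L,\qquad\fn_\infty=\g(h_\infty\ge2),
\]
where $t_0$ is a large odd integer. The eigenvalues of $h_\infty$ on $\VV$ are even.

\begin{proposition}\label{prop:aux}
The functions $g\mapsto\cF_{N_\infty,f}(g\Phi)$ on the cover of $G$ lie in $\pi$ and are not all zero. The centre of $\GL(L)$ acts on this map by a character. For $v\notin S$ we have $(\cE_v)_{N_\infty,f}\simeq\pi_v$.
\end{proposition}

\begin{proof}
Choose rational $c_i$ such that $f_U+\sum_{i\ge1}c_iy^ie_U^{i-1}$ has characteristic polynomial $(T^d-y^d)/(T+y)$. Put
\[
X=1\otimes f_U+\sum_ic_if^i\otimes e_U^{i-1}\in\mathfrak{sp}(\WW).
\]
Then $\tr_UX=f$, and $X^d=f^d\otimes1=0$ by Cayley--Hamilton. Apply situation (b) in $\mathfrak{sp}(\WW)$, with the triple of $1\otimes f_U$, with $Z=h_\infty$ and with $\fr'=\fn_\infty$. By Lemma \ref{lem:rigid} only $x=0$ occurs. So our coefficient is a transform of the $X$-coefficient of $\cR$ for the even grading $h_\infty\otimes1+1\otimes h_U$.

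A Jordan block of $f$ of size $a$ contributes to $\WW$ the module
\[
F[y,T]\big/\big(y^a,(T^d-y^d)/(T+y)\big),
\]
with $T$ acting by $X$. For $a=d$ it is free over $F[T]/T^d$. For $a=d-1$ it is the sum of a free module and a line. Hence $\WW$ is the orthogonal sum of a free part and $V\otimes\ell$, where $\ell\subset U\otimes U$ is a line. The free part of $U\otimes U$ has even blocks, so it is hyperbolic and $\ell\simeq\langle1\rangle$. Thus $V\otimes\ell$ is isometric to $V$, compatibly with $G$.

Complete $X$ to a triple which is compatible with the grading and commutes with $G$ and $Z_L$. The grading is then $h_X+Z_X$, where $Z_X$ is zero on $V\otimes\ell$ and has odd eigenvalues on the free part. Let $\mathcal Q$ be the multiplicity space of the blocks on which $Z_X>0$. By Lemma \ref{lem:rigid} we can deform to $h_X+tZ_X$ with $t$ small. There the group is normalized by $\GL(\mathcal Q)$.

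From there we can deform to infinity along any positive regular element of $\mathfrak{gl}(\mathcal Q)$. We arrive at the map of Lemma \ref{lem:res}, which is invariant under the corresponding maximal unipotent subgroup of $\GL(\mathcal Q)$. Varying the element, we see that $\SL(\mathcal Q)(\A)$ acts trivially on the coefficient for small $t$. Finally $G$ acts through $\SL(\mathcal Q)\times\Sp(V\otimes\ell)$, and the centre of $\GL(L)$ acts through $\GL(\mathcal Q)$. The same steps apply to the local coinvariants.
\end{proof}

\section{A Siegel--Weil formula}\label{sec:SW}

\subsection{A coefficient of the kernel}
Put $\theta(\Phi)(g,g')=\cF_{N_U}(gg'\Phi)$. Apply situation (b) with the triple of $f_U$, with $Z=h'$, $\fr'=\fn'$ and $X=f$. There is no $x\ne0$ for $t<1$, because $-(d-2)+t(d-1)<1$. Thus $\cF_{N_UN'}=I_{N_UN',N_2}\cF_{N_2}$, where
\[
\fn_2=\g(h\ge2)+\fl,\qquad\fl=\g(h=1,\,h'<0)=\fl_+\oplus\fl_- .
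\]
Here $\fl_\pm$ is an isotropic subspace of the symplectic space $V\otimes(U\otimes L_\pm)(h=1)$. The quadratic space $(U\otimes L_\pm)(h=1)$ has dimension $d-1$. Its subspaces $h_U>0$ and $h_U<0$ are both maximal isotropic, and the line $h_U=0$ is orthogonal to the second. By Witt's theorem $\fl_\pm^\perp/\fl_\pm\simeq V$, with Weil representations $\omega$ and $\bar\omega$ respectively.

The element $Z_L$ polarizes $\fl^\perp/\fl$. Let $N_3$ be obtained by adding the positive part to $N_2$, and let $y(v)$, $v\in V$, parametrize the negative part. One root exchange leads from $\fn_3$ to $\g(h\ge2)+\g(h=1,Z_L>0)$. The deformation along $Z_L$ then leads to $\fn_\infty$, with only $x=0$ by Lemma \ref{lem:rigid}. By Proposition \ref{prop:aux}, the formula $Q(\Phi)(v)(g)=\cF_{N_3}(g\,y(v)\Phi)$ therefore defines a non-zero map
\[
Q:\cR\to\cS(V(\A))\otimes\pi=\omega\otimes\Omega .
\]
It is equivariant under $G$ and the Heisenberg group of $\fl^\perp/\fl$, which act irreducibly on the target. For $v\notin S$ it factors through $(\cE_v)_{N_2}\simeq\omega_v\otimes\Omega_v$. So $Q=Q_S\otimes\bigotimes Q_v$, where $Q_S$ has dense image and $Q_v$ is onto and preserves spherical vectors. Fourier expansion gives
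\begin{equation}\label{eq:sum}
\cF_{N_2}(g\Phi)=\sum_{v\in V(F)}Q(\Phi)(g^{-1}v)(g).
\end{equation}
Let $\zeta(a)$ be a lift of the scalar $a\in\A^*$ in $\GL(L)$. By Proposition \ref{prop:aux} there is a character $\chi$ such that
\begin{equation}\label{eq:scale}
Q(\zeta(a)\Phi)(v)=\chi(a)Q(\Phi)(av).
\end{equation}

\subsection{An asymptotic formula}

\begin{lemma}\label{lem:asym}
Let $Q\in\cS(V(\A))\otimes\pi$ and $\varphi\in\pi$. Put $\Theta_a(g)=\sum_vQ(ag^{-1}v)(g)$. Let $|a|\to\infty$ through ideles for which $\Theta_a$ is rapidly decreasing. Then
\[
\int_{[G]}\Theta_a\bar\varphi=
\begin{cases}\ip{Q(0)}{\varphi}+o(1)&\text{if $\pi$ is cuspidal},\\
2j\log|a|\,\ip{Q(0)}{\varphi}+O(1)&\text{if $\pi=\tau\rtimes\pi_0$}.\end{cases}
\]
\end{lemma}

\begin{proof}
We have $\Theta_a\to Q(0)$ with a uniform polynomial bound. This settles the first case.

In the second, let $P$ be the inducing parabolic subgroup and $W$ the $j$-dimensional isotropic space it stabilizes. The truncation of $\varphi$ is rapidly decreasing and contributes $O(1)$. What remains is $j\int_{y_0}^\infty\beta(y)\,dy/y$. Here $\beta(y)$ is the normalized pairing of the constant terms of $\Theta_a$ and $\varphi$ along $P$, at a central element of $\GL_j$ of norm $y$. The constant term of $\varphi$ is cuspidal on the Levi subgroup, so it absorbs polynomial growth there.

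Up to $O(y^{-M})$, uniformly in $a$, we may replace the values of $Q$ by their constant terms and discard the terms $v\notin W^\perp$. The terms $v\in W^\perp\smallsetminus W$ unfold to integrals over cosets of $W(\A)$. They give $y^jb(a)$ with $b(a)=O(|a|^{-M})$. For $y\le|a|$ the terms $v\in W$ give $2\ip{Q(0)}{\varphi}+O((y/|a|)^M)$. The factor $2$ counts the two orthogonal pieces of the constant term. For $y\ge|a|$ they give $c\,(y/|a|)^j+O((|a|/y)^M)$, by Poisson summation. In this range the two multiples of $y^j$ cancel, because $\Theta_a$ is rapidly decreasing. Now integrate over $y$.
\end{proof}

\subsection{The lift of $\pi$}
Let $z_1$ be a Hecke operator on the cover of $G(F_w)$ whose Satake transform is a high power of $\det(1-q_w^{-1}\Pi_w\otimes c)$. It does not vanish at $\pi_w$, and we normalize its value there to be $1$. Let $\Phi$ and $\varphi\in\pi$ be unramified at $w$. By Corollary \ref{cor:app}(1) and Lemma \ref{lem:decay}, $\theta(z_1\Phi)$ is rapidly decreasing in $g$, with polynomial dependence on $g'$. So
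\[
\sF(g')=\int_{[G]}\theta(z_1\Phi)(g,g')\overline{\varphi(g)}\,dg
\]
is an automorphic function. Put $Q'=I_{N_UN',N_2}Q$.

\begin{proposition}\label{prop:SW}
We have $\sF=E^*(\sff)$ for a section $\sff\in\Ind\Pi$ which satisfies
\[
I_{N',N_L}W_\sff(g')=\ip{Q'(g'\Phi)(0)}{\varphi}.
\]
\end{proposition}

\begin{proof}
We may project to a $K$-type of $G'$. By Corollary \ref{cor:app}(2), $\sF$ is a generalized Hecke eigenfunction with eigenvalues $\Pi\boxplus\Pi$ at almost every place. Using two residual characteristics, we see that each cuspidal component is finite under a dense group of central translations. So it is an exponential polynomial.

By \cite{JS}, each summand in the parameter of the metaplectic factor of a cuspidal datum occurs with even multiplicity. That parameter is elliptic, so it is zero. Thus the support of $\sF$ is the class of $\rho=\Pi_1\otimes\dots\otimes\Pi_k$, respectively $\rho=\Pi_1\otimes\dots\otimes\Pi_k\otimes\tau\otimes\tau^\vee$.

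We compute $\cF_{N'}(\zeta(a)g'\sF)$ for $|a|\to\infty$ in two ways. First deform along $Z_L$ in $G'$ and use \S\ref{ss:decay}. Then use \eqref{eq:sum}, \eqref{eq:scale} and Lemma \ref{lem:asym}. With $\kappa(g')=\ip{Q'(g'\Phi)(0)}{\varphi}$ we get
\begin{equation}\label{eq:asy}
\chi(a)^{-1}I_{N',N_L}\cF_{N_L}(\zeta(a)g'\sF)=
\begin{cases}\kappa(g')+o(1),\\2j\log|a|\,\kappa(g')+O(1),\end{cases}
\end{equation}
in the two cases. The left side is a finite function of $a$. It determines the constant term of $\sF$ along the stabilizer of $L$, by the injectivity of $I$ and Lemma \ref{lem:MS}(2). Since $\kappa\ne0$ for some data, $\chi$ corresponds to the central character of one of the conjugates of $\rho$.

Let $\partial$ be the derivative in the direction $Z_L$, and let $p=p_\rho$ be as in Lemma \ref{lem:MS}. Use the coordinates $H_i=\log|\det|$ on the blocks $\Pi_i$, and similarly $x$, $y$ on the blocks $\tau$, $\tau^\vee$. The group $W(\rho)$ contains the $2^k$ sign changes of the $H_i$.

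Let $\pi$ be cuspidal. By \eqref{eq:asy}, $\partial p=0$. By Lemma \ref{lem:MS}(1), all conjugates of $\partial$ under $W(\rho)$ kill $p$. So $p$ is a constant $\sff$ and $\sF=2^{-k}E(\sff,0)$. The formula for $W_\sff$ is \eqref{eq:asy}.

Let $\pi$ be Eisenstein. Now $W(\rho)$ also contains the reflection $(x,y)\mapsto(-y,-x)$, whose intertwining operator is $-1$ \cite{KS}. So $p$ is odd in $x+y$. If $\partial p=0$, the preceding argument shows that $p$ is independent of $x+y$, whence $\sF=0$. Therefore $\chi$ corresponds to the central character of $\rho$ itself.

The conjugate of $\rho$ containing $\tau\otimes\tau$ has a different central character, since $\omega_\tau^2\ne1$. By \eqref{eq:asy}, $\partial$ kills its component. Transporting this to $\rho$ and using the sign changes, we find that $p$ depends only on $x+y$. Moreover $\partial^2p=0$ by \eqref{eq:asy}. Hence $p=(x+y)\sff$, where $\sff$ is fixed by the intertwining operators of the sign changes.

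The top part of $\partial_uE(\sff,0)$ is $2^{k+1}(x+y)\sff$. So $\sF-E^*(\sff)$ has degree zero, and it vanishes by oddness. Finally $x+y=2j\log|a|$ at $\zeta(a)$, so \eqref{eq:asy} gives the formula for $W_\sff$.
\end{proof}

\section{Proof of Proposition \ref{prop:MI}}\label{sec:MI}

\subsection{The map $q$}
We now pass from $N_UN^\sharp$ to $N_2$ by treating $L_+$ and $L_-$ in turn. Put $h_1=h_U+h_+$ and $f_1=f_U+f_+$.

First apply (b) with the triple of $f_U$, with $Z=h_+$, $\fr'=\g'(h_+\ge2)$ and $X=f_1$. It ends at $\fn_1=\g(h_1\ge2)+\fl_+$. The resulting transform $I_+$ commutes with $G$ and $J\rtimes H$. Next apply (b) with the triple of $f_1$, with $Z=h_-$, $\fr'=\fn_H$ and $X=f$, keeping $\fl_+$ in the group. It ends at $\fn_2$. The resulting transform $I_-$ commutes with $G$ and with the Heisenberg group of $\fl_+^\perp/\fl_+$. As before, there is no $x\ne0$ in either deformation.

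We claim that
\begin{equation}\label{eq:flat}
I_+I_-=I_{N^\sharp,N'}\,I_{N_UN',N_2},\qquad I_{N^\sharp,N'}\,I_{N',N_L}=I_{N^\sharp,N_L}.
\end{equation}
Here $I_{N^\sharp,N'}$ comes from (b) in $G'$, with the triple of $f_+$ and $Z=h_-$. In the first identity only the blocks $V\otimes U\otimes L_\pm$ and $L_+\otimes L_-$ of $\g$ change. On each side, each block changes in exactly one of the two steps. So both sides are canonical by Lemma \ref{lem:comp}.

For the second identity, note that $\mathfrak{sp}(L_+)$ projects isomorphically onto $\g'(Z_L<0)$. Hence $\fn'=(\fn'\cap\fn^\sharp)+(\fn'\cap\fn_L)$. An element of $\fn^\sharp\cap\fn_L$ of $h'$-weight $\le0$ lies in both $L_+\otimes L_-$ and $\g'(Z_L>0)$, so it is zero. Lemma \ref{lem:comp} applies again.

Let $\cK$ be the algebraic tensor product of $\cR$, $\bar\omega_V$ and $\bar\omega_{L_-}$. For $\Psi=\Phi\otimes\bar\eta_1\otimes\bar\eta$, let $q(\Psi)\in\Omega$ be the contraction of $I_-Q(\eta*\Phi)\in\omega\otimes\Omega$ with $\eta_1$. The factorization of $q$ and the assertions on its image follow from those for $Q$.

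\subsection{The identities}
We first prove (3). For $\sD$, it follows from Lemma \ref{lem:decay} and Corollary \ref{cor:app}(1). The function $\varphi\bar\vartheta$ is approximated in each cusp by the product of the constant terms. Its exponents at $w$ lie in $\Pi_w\nu^{1/2}$, so $z$ kills this product.

Let $\xi=\varphi\otimes\bar\eta_2$. There is a Schwartz function on the Heisenberg group of $\fl_+^\perp/\fl_+$ which acts in $\omega$ by $\ip{\cdot}{\eta_1}\eta_2$. Apply it to $\Phi$ to get $\Phi_1$. Choose $\Phi_2$ such that $I_+\ell(\Phi_2)=\ell(\Phi_1)$ for all $\ell$. Then
\begin{equation}\label{eq:key}
I_+I_-Q(h\eta*h\Phi_2)=\eta_2\otimes q(h\Psi),\qquad h\in H(\A).
\end{equation}
Let $\sff$ be attached to $(\Phi_2,\varphi)$ by Proposition \ref{prop:SW}. Evaluate \eqref{eq:key} at $v=0$ and pair with $\varphi$. By \eqref{eq:flat}, this is \eqref{eq:diag}.

Next sum \eqref{eq:key} over $v$. By \eqref{eq:sum} and \eqref{eq:theta},
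\[
\cW\big(h\cD(\theta(\Phi_2)(g,\cdot),\eta)\big)=\vartheta(\eta_2)(g)\,\iota q(h\Psi)(g).
\]
Apply $z^2$ in $h$. By the Hecke relation in (1), proved below, the right side becomes $\vartheta(\eta_2)\iota(z^2q(h\Psi))$, which is rapidly decreasing. Apply $z_1$ in $g$ and integrate against $\bar\varphi$. Since $z_1$ acts by $1$ on $\pi_w$ and $z$ is self-adjoint, we obtain \eqref{eq:MI}.

\subsection{The Hecke relation}
Let $v\notin S$. By the Stone--von Neumann theorem, the $f_1$-coinvariants of $\cE_v$ for $\g(h_1\ge2)$ are the tensor product of the Weil representation of $\g(h_1=1)$ with a representation $\mathcal M$ of $G\times H$. The map $q_v$ factors through $\mathcal M$, and the local form of $I_-$ shows that it induces $\mathcal M_{N_H,f_-}\simeq\Omega_v$.

Apply (b) with the triple of $f_+$, with $Z=h_U$ and $X=f_1$, and with $\fr'$ the algebra $\fn_U$ of $V\otimes U\oplus L_-$. Again there is no $x\ne0$. Hence
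\[
\mathcal M\simeq\theta_{V,L_-}(\cD\cE_v),
\]
compatibly with spherical vectors.

The Bernstein centre of $H$ acts on $\Omega_v=\mathcal M_{N_H,f_-}$ and commutes with $G$. Let $\sigma$ be tempered and unramified, and let $p:\Omega_v\to\sigma$ satisfy $p(\xi_v^0)\ne0$. By multiplicity one, the centre acts on $p$ by a character. By Corollary \ref{cor:app}(3), for almost all $\sigma$ this character is the Satake parameter of $\sigma$. Thus $q_v(t\Psi_v^0)-t\xi_v^0$ is killed by all maps to almost all tempered $\sigma$. It is zero by the Plancherel formula for $\Omega_v$. \qed

\section{Proof of Theorem \ref{thm:eq}}\label{sec:spec}

\subsection{Separation of the spectrum}
Apply to \eqref{eq:MI} a Hecke operator $t$ supported away from $w$ and from the ramification of the data. By Proposition \ref{prop:MI}(1), $\cW(t\sD)=\ip{t\,\iota(zq\Psi)}{\iota(z\xi)}$. By part (3) and Sobolev's lemma, both sides are integrals of the Satake transform of $t$ against finite measures on the compact space of unitary Hecke eigenvalues. The measures agree by the Stone--Weierstrass theorem. So for every Borel set $C$ of eigenvalues,
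\begin{equation}\label{eq:meas}
\cW(h\sD_C)=\ip{\iota(z\,q(h\Psi))_C}{\iota(z\xi)_C},\qquad h\in H(F_S),
\end{equation}
where the subscript denotes spectral projection.

\subsection{The local identity}
Fix $\Psi\in\cK_S$ and a finite sum $\xi\in\Omega_S$ of tensors of $K$-finite vectors. For a representation $\sigma$ of $G(F_S)$ put
\[
\alpha_\sigma(\xi_1,\xi_2)=\int_{G(F_S)}\ip{g\xi_1}{\xi_2}\tr\sigma(g^{-1})\,dg,\qquad B_\sigma(h)=\alpha_\sigma(q_S(h\Psi),\xi).
\]
In a family $\Ind(\delta\otimes\lambda)$ this converges, and is holomorphic, for $\Re\lambda$ small.

\begin{lemma}\label{lem:LC}
For almost every tempered $\sigma$, the $K$-finite projections of $B_\sigma$ lie in the Whittaker model of the generic member of the packet of $\sigma$.
\end{lemma}

\begin{proof}
We may assume that $\sigma=\Ind(\delta\otimes\lambda)$ with $\lambda$ in general position, and that $\alpha_\sigma\ne0$. Then $\sigma$ is weakly contained in $\Omega_S$.

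Take two further places $w'$, $w''$. The local integrals of \cite{GRS1} are entire and non-zero for a generic supercuspidal representation. So $\Omega_{w'}$ has a supercuspidal summand; let $\xi_{w'}\ne0$ lie in it. Let $\eta_i$ run over an orthonormal basis of the vectors in $\omega_{w''}$ fixed by the lattice $a^{-1}V(\mathcal O_{w''})$, where $a\in F_{w''}^*$ is large. Let $\xi_i^S$ have the components $\xi_{w'}$ and $\varphi^0_{w''}\otimes\bar\eta_i$, and be unramified elsewhere.

For $\xi'$ in the algebraic tensor product at $S$, the functions $\iota(z(\xi'\otimes\xi_i^S))$ are cuspidal. By \eqref{eq:theta} and Lemma \ref{lem:asym}, the average over $i$ of their diagonal matrix coefficients on $G(F_S)$, suitably normalized, tends to that of $\xi'$ as $|a|\to\infty$. Hence $\sigma$ is a Fell limit of components $\sigma^*_S$ of cuspidal representations $\sigma^*$, each of which is not orthogonal to one of these functions.

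Fix such a $\sigma^*$ and the corresponding $\xi_i^S$. Choose $\Psi^S$ with $q\Psi^S=\xi_i^S$, and take $C$ in \eqref{eq:meas} to be the eigenvalue of $\sigma^*$. The right side is not identically zero, since $q_S$ has dense image. So a discrete representation of $H$ with this eigenvalue is generic, and $\sigma^*$ has a generic parameter $\Sigma^*$. The left side is then a Whittaker function for the generic member of $\Sigma^*_S$. The right side is a finite sum over inequivalent representations, which we can separate by varying $\xi$. By multiplicity one, the assertion of the lemma holds for $\sigma_S^*$, provided that $\alpha_{\sigma_S^*}$ converges.

It remains to pass to the limit. Fell convergence bounds the minimal $K$-types and the infinitesimal characters. So along a subsequence $\sigma^*_S$ is a constituent of $\Ind(\delta_1\otimes\lambda^*)$, with $\lambda^*\to\lambda_1$, and $\sigma$ is a constituent of $\Ind(\delta_1\otimes\lambda_1)$. The infinitesimal character of a tempered representation has half-integral real part. The bound in \S\ref{ss:par} therefore forces $\Re\lambda_1=0$. Thus we may take $(\delta_1,\lambda_1)=(\delta,\lambda)$, and the nearby induced representations are irreducible. Now $B$ is continuous in $\lambda^*$, and so is the finite-dimensional space of Jacquet integrals of a given $K$-type.
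\end{proof}

Put $\sA(h)=\ip{q_S(h\Psi)}{\xi}$. By \eqref{eq:diag} it is a Harish-Chandra--Schwartz Whittaker function.

\begin{proposition}\label{prop:loc}
For every tempered parameter $\Lambda$ of $G(F_S)$ we have $\sA_\Lambda=\sum_{\sigma\in\Lambda}B_\sigma$.
\end{proposition}

\begin{proof}
Let $\mathsf C_\Lambda$ be the difference. By \eqref{eq:WP} and Harish-Chandra's Plancherel formula, $\int\mathsf C_\Lambda\,d\mu(\Lambda)=0$. Convolve with a $K$-finite test function, and modify it by the Bernstein centre and by Arthur's multipliers \cite{Ar2}. These separate infinitesimal characters, whose fibres are finite. So for almost every infinitesimal character, a combination with positive coefficients of the convolved functions $\mathsf C_\Lambda$ in the fibre vanishes. By Lemma \ref{lem:LC} they lie in the Whittaker models of inequivalent irreducible representations. Hence $\mathsf C_\Lambda=0$ almost everywhere. Both sides are continuous in each induced family, so the identity holds everywhere.
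\end{proof}

\subsection{Conclusion}
Take data unramified outside $S$. Suppose first that $\sigma$ is cuspidal, and take $C=\{\Sigma\}$ in \eqref{eq:meas}. Cancel the non-zero eigenvalue of $z^2$. The left side becomes $\sum_\phi\ip{\cD(E^*(\sff),\eta)}{\phi}\cW(\phi)$, summed over an orthonormal basis of the generic member. By Lemma \ref{lem:RS}, \eqref{eq:LMM} and \eqref{eq:diag}, this is $c\,\sA_{\Sigma_S}(e)$, where $c$ is the constant in Theorem \ref{thm:eq}. Proposition \ref{prop:loc} and the density of the image of $q_S$ give
\begin{equation}\label{eq:final}
\sum_{\sigma_1}\sum_{\phi\in\sigma_1}\cP(\xi_1\otimes\bar\phi)\overline{\cP(\xi_2\otimes\bar\phi)}
=c\sum_{\sigma_2\in\Sigma_S}\alpha_{\sigma_2}(\xi_1,\xi_2),\qquad\xi_1,\xi_2\in\Omega_S .
\end{equation}
Here $\sigma_1$ runs over the automorphic representations with parameter $\Sigma$ that are unramified outside $S$.

Suppose next that $\sigma=\tau\rtimes\sigma_0$. Take for $C$ the Borel subsets of the line of parameters $\Sigma_0\boxplus\tau\nu^s\boxplus\tau^\vee\nu^{-s}$, $s\in i\R$. By \cite{JS} and \S\ref{ss:par}, the spectrum over this line consists of the families $\tau\nu^s\rtimes\sigma_{0,1}$, where $\sigma_{0,1}$ has parameter $\Sigma_0$. The spectral measure is the same multiple of $ds$ for $G$ and for $H$. Comparing densities, we get \eqref{eq:final} for almost all $s$, and by continuity for all $s$.

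In either case each term of \eqref{eq:final} factors through an isotypic quotient of $\Omega_S$, and the $\sigma_{1,S}$ are pairwise inequivalent. So the identity holds term by term. By multiplicity one, an invariant Hermitian form on $\Omega_S\otimes\bar\sigma_S$ which factors through the coinvariants is determined by its trace over $\sigma_S$. This proves Theorem \ref{thm:eq}, and with it Theorem \ref{thm:main}. \qed

\appendix

\section{Exponents at unramified places}

Fix $v\notin S$. The following computation is an analogue of Kudla's filtration \cite{Ku}. For any representation we pass to its summand in the Bernstein component of the unramified principal series. Its \emph{exponents} are the characters $(x_1,x_2,\dots)$ occurring in the normalized Jacquet module for the Borel subgroup. The parameter of an exponent is $\phi=\sum(x_i+x_i^{-1})$, in the group ring of the unramified characters.

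Let $\cE$ be a representation of $\Sp(\VV)$ or $\Mp(\VV)$, of finite length and of depth at most $d$. Let $\sM$ be a multiset of $d$ characters with product $\nu^{-\dim\VV/2}$. A \emph{move} picks $\mu\in\sM$, outputs $\mu\nu^{1/2}$ and replaces $\mu$ by $\mu\nu$. We say that $\cE$ has \emph{type} $\sM$ if every exponent is the output of a sequence of moves. The type is \emph{balanced} if the final multiset is always self-dual. In that case
\begin{equation}\label{eq:bal}
(\nu^{1/2}-\nu^{-1/2})\phi=\sM^\vee-\sM .
\end{equation}
By the geometric lemma, $\cR_v$ has balanced type $\Pi_v\nu^{-(2b+1)/2}$.

\begin{proposition}\label{prop:app}
Let $\cE$ have type $\sM$, and put $\kappa=\dim V$.
\begin{enumerate}
\item The representation $\theta_{V,0}(\cE)$ has type $\sM^\vee\nu^{-\kappa/2}$, which is balanced if $\sM$ is. For any $V'$, the exponents of the main terms of $\theta_{V,V'}(\cE)$ on $\Sp(V)$ begin with an element of $\sM^\vee\nu^{(1-\kappa)/2}$.
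\item The representation $\cD\cE$ has type $\sM\nu^{1/2}$. Without any hypothesis on the depth, the general linear exponents of its main terms are those of $\cE$ multiplied by $\nu^{1/2}$.
\item Let $(\phi,\phi')$ be the parameters of an exponent of $\theta_{V,V'}(\cE)$. If the type is balanced, then
\[
(\nu^{1/2}-\nu^{-1/2})(\phi'-\phi)=\nu^{-\kappa/2}\sM^\vee-\nu^{\kappa/2}\sM .
\]
If $\dim V=\dim V'$ then, balanced or not, $\phi=\phi'$ unless $\phi$ meets a fixed finite set.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cE^{(i)}$ be the Whittaker coinvariants of the Jacquet module for $\GL_i$. A generic irreducible representation of $\GL_i$ has an exponent with non-increasing real parts. So the constituents of $\cE^{(i)}$ arise from moves at $i$ distinct members of $\sM$, and the centre of $\GL_i$ acts by the product of the outputs.

We use the local form of situation (a), and normalize coinvariants by the square root of the modulus. In \eqref{eq:cross} the normalized action of the cocharacter $Z$ is then shifted by $\nu^{\beta/2}$, where $\beta$ is the trace of $Z$ on $\fc/\fc\cap\fr'$. The characters $\gamma_\psi$ match throughout, because they are compatible with direct sums and $U$ is the sum of $\langle1\rangle$ and a hyperbolic space. A subscript $0$ denotes removal of a hyperbolic plane.

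(1) Deform along the cocharacter of an isotropic line in $V$. The main term is $\theta_{V_0,V'}(\cE^{(d-1)})$. For $V'=0$ it is the only term, by Lemma \ref{lem:rigid}. The total shift is $\beta=(d-2)(\kappa-1)+\dim V'$. If $\mu$ is the member that is not moved, the exponent is
\[
\mu^{-1}\nu^{(d-1-\dim\VV+\beta)/2}=\mu^{-1}\nu^{(1-\kappa)/2}.
\]
This is a move for $\sM^\vee\nu^{-\kappa/2}$, and the remaining multiset changes accordingly. Induction gives the type and the finite length. For the main term of another maximal parabolic subgroup, continue with this deformation inside its general linear factor. Lemma \ref{lem:rigid} applies there too.

(2) Deform along the cocharacter of an isotropic subspace of $\VV_0$. Each of its basis vectors contributes one dimension to $\fc$, so the shift is $\nu^{1/2}$. If the depth is at most $d$, only the main term occurs.

(3) We use induction on $\dim V'$. The case $V'=0$ is (1) and \eqref{eq:bal}. Deform along the cocharacter of an isotropic vector $e'\in V'$. The only expansion is at $t=d-1$. Its characters $x$ correspond to vectors $e\in V$, which form two orbits.

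\emph{The closed orbit.} It gives $\theta_{V,V_0'}(\cE^{(1)})$ with $\beta=\kappa$. Thus $\phi'$ gains $(\mu\nu^{(\kappa+1)/2})^{\pm1}$, which matches the change in the right side of the formula.

\emph{The open orbit.} Let $P$ be the stabilizer of $Fe$ in $\Sp(V)$. If $X\in f_U+x+\fr_{t+}^\perp$ and $X^d=0$, the lowest component of $X^de'$ in $V\otimes U$ shows that $\tr_UX$ preserves $Fe$. By the depth condition, neither the centre of the unipotent radical of $P$ nor its abelianization has a non-trivial character on the fibre at $e$. So this radical acts trivially.

The element $f_U+x$ has two dual blocks of size $d$, one of them spanned by $e'$ and $e\otimes U$. Deform along their cocharacter. By Lemma \ref{lem:rigid} the fibre is $\theta_{V_0,V_0'}(\cE^{(d)})$, with $\beta=\dim\VV-d$. The centre of $\GL_d$ acts on the constituents of $\cE^{(d)}$ by $\nu^{(d-\dim\VV)/2}$, which cancels the shift. The expansion at $t=d-1$ contributes a further $\nu^{\kappa/2}=\delta_P^{1/2}$.

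So the open piece is obtained by normalized induction from $P$, and the exponents at $e$ and at $e'$ are inverse to each other. They cancel in $\phi'-\phi$. The right side of the formula is unchanged when $(\sM,\kappa)$ becomes $(\sM\nu,\kappa-2)$. This proves the formula.

Finally let $\dim V=\dim V'$. If only open orbits occur, then $\phi=\phi'$. Otherwise the induction reaches $V'=0$ with $V\ne0$, and by (1) $\phi$ meets a fixed finite set.
\end{proof}

By (1), $\cE_v$ has balanced type $\Pi_v\nu^{-(d+1)/2}$. A Hecke operator that vanishes on the support of a cyclic Hecke module is nilpotent on it. We therefore obtain the statements used above.

\begin{corollary}\label{cor:app}
Let $\dim V=d$ and $V'=L_+\oplus L_-$.
\begin{enumerate}
\item For data unramified at $w$, the operator $z_1$ kills the main terms of $\theta(\Phi)$ on $G$, and $z$ kills those of $\cD(E^*(\sff),\eta)$.
\item In the submodule of $\theta_{V,V'}(\cE_v)$ generated by the spherical vector, an unramified subquotient $\pi_v\otimes\pi'$ has $\pi'$ with Satake parameter $\Pi_v+\Pi_v$.
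\item In the submodule of $\theta_{V,L_-}(\cD\cE_v)$ generated by the spherical vector, an unramified subquotient $\sigma\otimes\sigma'$ has equal Satake parameters, unless that of $\sigma$ meets a fixed finite set.
\end{enumerate}
\end{corollary}

\end{document}
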